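# Pipelined Local Rounding: Deterministic (Δ+1)-Coloring in Õ(log^{8/5} n) Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We give deterministic distributed algorithms for $(\Delta+1)$-coloring that take $O(\log^{8/5}n\cdot\log^*n)$ rounds in LOCAL and $O(\log^{3/2}\Delta\cdot\log n)$ rounds in CONGEST. The best previous bounds of these forms were $\tilde O(\log^{5/3}n)$ and $O(\log^2\Delta\cdot\log n)$. The randomized LOCAL complexity improves to $\tilde O((\log\log n)^{8/5})$. With $(1+\varepsilon)\Delta$ colors, we obtain $\tilde O(\log^{3/2}n)$ rounds in LOCAL and $\tilde O(\log\Delta)\cdot\log n$ rounds in CONGEST. We use local rounding, and show that its first-order error cancels when neighbors are kept at different stages of the rounding.

## 1. Introduction

The network is an $n$-node graph of maximum degree $\Delta$ with unique $O(\log n)$-bit identifiers. Nodes know $n$ and $\Delta$ and communicate in synchronous rounds. Messages are unbounded in LOCAL and have $O(\log n)$ bits in CONGEST. Local computation is unrestricted. Logarithms are binary, and $\tilde O(x)$ means $x\log^{O(1)}x$.

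In *(deg+1)-list coloring*, each node $v$ has a list of at least $\deg(v)+1$ integers, and we seek a proper coloring from these lists. This generalizes $(\Delta+1)$-coloring.

### Previous results

Linial [Lin] asked for the deterministic complexity of $(\Delta+1)$-coloring in terms of $n$. Rozhoň and Ghaffari [RG] gave the first polylogarithmic bound. The best known bounds, as surveyed in October 2026 by Fuchs and Kuhn [FK], appear below.

| Setting | Best previous | This paper |
|---|---|---|
| Deterministic LOCAL | $\tilde O(\log^{5/3}n)$ [GG24] | $O(\log^{8/5}n\cdot\log^*n)$ |
| Deterministic CONGEST | $O(\log^2\Delta\cdot\log n)$ [GK] | $O(\log^{3/2}\Delta\cdot\log n)$ |
| Randomized LOCAL | $\tilde O((\log\log n)^{5/3})$ [GG24, CLP] | $\tilde O((\log\log n)^{8/5})$ |

For small $\Delta$ there is also an $O(\sqrt\Delta+\log^*n)$-round algorithm [FK]. Barenboim and Elkin [BE] achieve $O(\log\Delta\cdot\log n)$ rounds, but with $\Delta^{1+\varepsilon}$ colors.

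### New results

**Theorem 1.** (deg+1)-list coloring can be solved deterministically in $O(\log^{3/2}\Delta\cdot\log n)$ LOCAL rounds. The same bound holds in CONGEST if colors have $O(\log n)$ bits.

**Theorem 2.** (deg+1)-list coloring can be solved deterministically in $O(\log^{8/5}n\cdot\log^*\zeta)$ LOCAL rounds, where $n$ bounds the size of each connected component and identifiers lie in $\{1,\dots,\zeta\}$.

**Theorem 3.** Fix $\varepsilon\in(0,1]$. Deterministically, one can compute:

- (a) a $(\Delta+1)$-coloring in $O(\log\Delta\,(\log\log\Delta)^2(\log n+\log^2\Delta))$ CONGEST rounds;
- (b) a $\lceil(1+\varepsilon)\Delta\rceil$-coloring in $O(\log\Delta\,(\log\log\Delta)^2\log n)$ CONGEST rounds;
- (c) a $\lceil(1+\varepsilon)\Delta\rceil$-coloring in $\tilde O(\log^{3/2}n)$ LOCAL rounds.

Applied to the line graph, Theorem 2 gives the same bound for $(2\Delta-1)$-edge coloring.

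It also gives the randomized bound in the table. Chang, Li and Pettie [CLP] solve $(\Delta+1)$-coloring with high probability in $O(\log^*n+T)$ rounds. Here $T$ is the deterministic time for (deg+1)-list coloring on components of size $\mathrm{poly}(\log n)$. See [GHMN] for a repaired proof of their shattering step.

We do not claim that these exponents are optimal, and we do not improve the bound for maximal independent set.

### Idea and credit

Faour, Ghaffari, Grunau, Kuhn and Rozhoň [FGGKR], generalizing [GK], derandomize an algorithm through a sequence of pairwise potential functions. Each step applies conditional expectations along a weighted defective coloring. Their work extends the $O(\log^2\Delta)$-round rounding of [GK] to other problems. It does not address whether coloring can be done faster.

The quadratic cost arises as follows. A node chooses its color by halving its list $k\approx\log\Delta$ times. One halving takes $O(1/\delta)$ rounds and loses a factor $1+O(\delta)$, so one needs $\delta\approx1/k$.

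We observe that the error has a special form: the endpoints of an edge behave like two *fair* coins with correlation at most $\delta$. If one endpoint is several halvings ahead, its current coin usually has no bearing on whether the other endpoint follows it. The correlation then has no first-order effect. By staggering the nodes, we reduce the amortized loss per halving to $1+O(\delta^2)$ for arbitrary lists (Section 3). For a common palette we do better still (Section 5).

Repeated splitting of the color space is used in [BKM, GK]. Combining local rounding with low-diameter clusters is due to Ghaffari and Grunau [GG23, GG24]. Our clustering in Section 4 follows their pipelined sampling and the clustering of Baswana and Sen [BS]. The hashing in Section 5 is similar to that of [FK].

## 2. One step of local rounding

The proofs of Theorems 1–3 use two published results.

* **[Lin]** A proper $O(\Delta^2)$-coloring can be computed in $O(\log^*n)$ CONGEST rounds.
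* **[GK, Lemma 2.3]** Suppose a graph has nonnegative edge weights and a proper $\zeta$-coloring, and let $\delta\in(0,1]$. In $O(1/\delta+\log^*\zeta)$ rounds, with $O(\log\zeta)$-bit messages, one can compute an $O(1/\delta)$-coloring whose monochromatic edges carry at most a $\delta$ fraction of the total weight.

Throughout, a proper $\zeta$-coloring is given. The first lemma is the basic step of [GK, FGGKR].

**Lemma 1.** Let each node have a distribution on a finite set of labels, and let
$$F(x)=\sum_v g_v(x_v)+\sum_{e=uv}f_e(x_u,x_v).$$
Take expectations over independent labels, and let $w_e\ge\max f_e-\mathbb Ef_e$. Assume that $v$ knows $g_v$, and that both endpoints of $e$ know $f_e$, $w_e$ and their two distributions. In $O(1/\delta+\log^*\zeta)$ rounds the nodes can choose labels with
$$F(x)\le\mathbb EF+\delta\sum_e w_e .$$

*Proof.* Compute the defective coloring for the weights $w_e$. Let $F'$ be $F$ without the terms of monochromatic edges, and process the color classes in turn. Given the earlier choices, the conditional expectation of $F'$ has no term involving two nodes of the current class. So these nodes can minimize it simultaneously and announce their labels. This gives $F'(x)\le\mathbb EF'$. The omitted terms exceed their expectations by at most $\delta\sum_e w_e$ in total. ∎

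For $f:\{\pm1\}^2\to\mathbb R$, define
$$\mathbb E_\delta f=\max_{|\xi|\le\delta}\ \frac14\sum_{x,y}(1+\xi xy)f(x,y).$$
If $f$ depends on only one argument, then $\mathbb E_\delta f=\mathbb Ef$. If $f\ge0$, then $\mathbb E_\delta f\le(1+\delta)\mathbb Ef$.

**Lemma 2.** For uniform labels in $\{\pm1\}$, the nodes can achieve
$$F(x)\le\sum_v\mathbb Eg_v+\sum_e\mathbb E_\delta f_e$$
in $O(1/\delta+\log^*\zeta)$ rounds.

*Proof.* Write $f_e=\alpha_0+\alpha_1x+\alpha_2y+\alpha_3xy$, so that $\mathbb E_\delta f_e=\alpha_0+\delta|\alpha_3|$. Move the linear terms into the node functions and apply Lemma 1 with $w_e=|\alpha_3|$. ∎

The next lemma uses the independent-set potential of [FGGKR]. Applied to the monochromatic edges of a tentative coloring, it selects nodes that may keep their colors.

**Lemma 3.** Fix a constant $C\ge1$. Suppose a graph has positive node weights $\omega_v$ of total $W$, and $\sum_{uv}\min(\omega_u,\omega_v)\le CW$. Then an independent set of weight at least $W/(8C)$ can be found in $O(\log^*\zeta)$ rounds.

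*Proof.* Apply Lemma 1 with $x_v\in\{0,1\}$, $\Pr[x_v=1]=1/(2C)$, $w_{uv}=\min(\omega_u,\omega_v)$, $\delta=1/(8C^2)$ and
$$F=-\sum_v\omega_vx_v+\sum_{uv}w_{uv}x_ux_v .$$
We get $F\le-\frac W{2C}+\frac W{4C}+\frac W{8C}=-\frac W{8C}$. For every edge with two selected endpoints, discard a lighter endpoint. The remaining selected nodes are independent and have weight at least $-F$. ∎

## 3. Pipelined rounding of arbitrary lists

**Proposition 4.** Let $k\ge1$, and let each node $v$ have a list $L_v$ whose size $s_v\le2^k$ is a power of two. In $O(k(\sqrt k+\log^*\zeta))$ rounds, the nodes can choose colors from their lists so that the number of monochromatic edges is at most
$$3\sum_{uv}(s_us_v)^{-1/2}.$$
The algorithm works in CONGEST if $\zeta$, $2^k$ and the colors are polynomially bounded in $n$.

Set
$$b=3000\lceil\sqrt k\rceil,\qquad\delta=1/b,\qquad\gamma=500\delta,\qquad\theta=\tfrac12-\gamma\in[\tfrac13,\tfrac12).$$

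### 3.1 Cells and potentials

Each node $v$ holds a *cell*, which is a half-open real interval. Its initial cell is $[\min L_v,\max L_v+1)$. The *size* of a cell is the number of colors of $L_v$ in it.

A cell of size $s\ge2$ splits into two *halves*, indexed by $\pm1$, where the second half starts at the $(s/2+1)$-st smallest color in the cell. Thus the left endpoint of a cell is always its smallest color. To *halve* is to replace the current cell by one of its halves.

Consider an edge $uv$ with current cells $I,K$ of sizes $s,t$. Put
$$a=|L_u\cap I\cap K|,\qquad c=|L_v\cap I\cap K|,\qquad p=a/s,\qquad q=c/t,$$
$$\Phi=\frac{(pq)^\theta}{\sqrt{st}}=\frac{(ac)^\theta}{(st)^{1-\gamma}},\qquad\Gamma=\frac{\min(a,c)}{st}.$$
Since $p,q\le1$ and $\theta\le1/2$,
$$\Gamma\le\Phi\le(st)^{-1/2}.\tag{1}$$

If $s=t=1$ and the two colors agree, then $\Gamma=1$. A uniformly random halving by either endpoint does not increase $\Gamma$ in expectation, because $\min(a_1,c_1)+\min(a_2,c_2)\le\min(a_1+a_2,c_1+c_2)$. Once $ac=0$, both potentials remain zero, and we ignore the edge.

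### 3.2 One block

The algorithm runs in blocks of $2b$ steps. A node is *active* in a block if its cell has size at least $2^b$ when the block starts. An edge is active if both endpoints are.

Each active node $v$ chooses a *delay* $d_v\in\{0,\dots,b-1\}$ and halves in steps $d_v+1,\dots,d_v+b$. For an active edge, with $p,q$ measured at the start of the block, let
$$\kappa=2^{-|d_u-d_v-\log(p/q)|}.$$
This is small when the endpoints work at different scales.

**Lemma 5.** Fix an active edge and the two delays. There are functions $\Psi_0,\dots,\Psi_{2b}\ge0$, where $\Psi_\tau$ depends on the two cells after step $\tau$, such that:

1. $\mathbb E_\delta\Psi_\tau\le\Psi_{\tau-1}$ in every state, where $\mathbb E_\delta$ is over the choices in step $\tau$;
2. $\Psi_{2b}\ge\Phi$ at the end of the block;
3. $\Psi_0\le e^{3000\delta}(1+660\kappa)\,\Phi$ at the start of the block.

*Proof.* In this proof, $I_0,K_0,s,t,a_0,c_0,p,q$ refer to the start of the block. The *depth* of a cell is the number of halvings since then. Put
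$$\bar d=\max(d_u,d_v),\qquad P=p\,2^{\bar d-d_u},\qquad R=q\,2^{\bar d-d_v}.$$
Name the endpoints so that $P\ge R$, breaking ties by identifier. Then $\kappa=R/P$ and $P\ge\max(p,q)$.

A step is *joint* if both endpoints halve in it. There are at most $b$ joint steps, which we number $g=0,1,\dots$. Just before joint step $g$, the cell of $u$ has size $a_02^{-g}/P$. At that time, therefore,
$$a\le m_g:=a_0\min(1,2^{-g}/P).\tag{2}$$
Just after that step, the cell of $v$ has depth $j_g=\bar d-d_v+g+1$.

**Definition of $\Psi$.** For current cells $I,K$, define two counts.

* $N$ is the number of depth-$b$ cells of $u$ inside $I$ whose left endpoint lies in $K$, plus the number of depth-$b$ cells of $v$ inside $K$ whose left endpoint lies in $I$.
* For a joint step $g$ not yet performed, $n_g$ is the number of pairs $(K',z)$ such that $K'\subseteq K$ is a depth-$j_g$ cell of $v$ and $z\in I$ is a left or right endpoint of $K'$.

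The quantities $a,c,N,n_g$ are *additive*: when $I$ or $K$ is split, their values on the two halves sum to the old value.

Let $r$ be the number of joint steps not yet performed, and let $U=\sum_g m_gn_g$, summed over those steps. If the current depths are $i,j$, set
$$A=(1+4\delta^2)^r\,a+3\delta(1+4\delta)^r\,U,$$
$$\Psi=2^{i+j}(st)^{\gamma-1}A^\theta c^\theta(N/2^b)^{2\gamma}.$$

**Property 1.** If nobody halves, nothing changes. If one endpoint halves, the doubling of $2^{i+j}$ cancels the probability $1/2$. Since $A,c,N$ are additive in such a step and $\theta+\theta+2\gamma=1$, Hölder's inequality gives the claim.

Now consider joint step $g$, with outcomes $(x,y)\in\{\pm1\}^2$. Let $\rho=1/\theta\in(2,3]$. By the same use of Hölder's inequality, it suffices to prove
$$\sum_{x,y}(1+\xi xy)^\rho A_{xy}\le A\qquad\text{for }|\xi|\le\delta.\tag{3}$$

The key cancellation is
$$\Big|\sum_{x,y}xy\,a_{xy}\Big|\le m_gn_g.\tag{4}$$
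If $n_g\ge1$, this follows from (2). If $n_g=0$, then $I$ contains no endpoint of either half of $K$. So $I$ is either disjoint from $K$ or contained in one half $y_0$ of $K$. In the first case all $a_{xy}$ vanish. In the second, $a_{1,y_0}=a_{-1,y_0}$ and the other two vanish. Either way the sum is zero.

Taylor's theorem gives $(1+w)^\rho\le1+\rho w+4w^2\le1+4\delta$ for $|w|\le\delta$. With (4), this yields
$$\sum_{x,y}(1+\xi xy)^\rho a_{xy}\le(1+4\delta^2)a+3\delta m_gn_g,$$
$$\sum_{x,y}(1+\xi xy)^\rho U_{xy}\le(1+4\delta)(U-m_gn_g).$$
Multiply these by $(1+4\delta^2)^{r-1}$ and $3\delta(1+4\delta)^{r-1}$ respectively, and add. The resulting coefficient of $m_gn_g$ is nonpositive, which proves (3).

**Property 2.** At the end, $i=j=b$ and $A=a$. If $ac>0$, the two cells intersect. One then contains the left endpoint of the other, so $N\ge1$. Hence
$$\Psi_{2b}\ge2^{2b(1-\gamma)}(st)^{\gamma-1}(ac)^\theta,$$
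and the right side is the final value of $\Phi$.

**Property 3.** The left endpoints of the depth-$j$ cells of $v$ are every $(t/2^j)$-th color of $L_v\cap K_0$. The interval $I_0$ contains $qt$ consecutive colors of this set, and so contains at most $q2^j+1$ of those endpoints. The symmetric statement holds for $u$. Every right endpoint except the last is also a left endpoint. Thus initially
$$N\le(p+q)2^b+2,\qquad n_g\le2q2^{j_g}+3=4R2^g+3 .$$

Let $h=\min\{b,\lceil\log(1/\max(p,q))\rceil\}$. Then $\max(p,q)\le2^{1-h}$, so $N/2^b\le6\cdot2^{-h}$. It follows that
$$(N/2^b)^{2\gamma}\le e^{4\gamma-\gamma h}.\tag{5}$$

If $h<b$, then $P\ge2^{-h}$. So in all cases $\sum_{g<b}\min(1,2^{-g}/P)\le h+2$, and
$$U\le a_0(4b\kappa+3h+6).$$
Using $(1+4\delta^2)^b\le1+8\delta$ and $(1+4\delta)^b\le55$, we get
$$A/a_0\le1+998\delta+495\delta h+660\kappa\le e^{1000\delta+\gamma h}(1+660\kappa).\tag{6}$$

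Finally, $\Psi_0/\Phi=(A/a_0)^\theta(N/2^b)^{2\gamma}$, and $(A/a_0)^\theta\le A/a_0$ because $A\ge a_0$. Multiplying (5) and (6) cancels the terms in $h$ and proves Property 3. ∎

### 3.3 Proof of Proposition 4

In each block, the *total potential* is the sum of $\Phi$ over active edges and of $\Gamma$ over the other edges. An inactive edge never becomes active. By (1), reclassifying edges between blocks therefore does not increase the total. Initially, the total is at most $\sum_{uv}(s_us_v)^{-1/2}$.

*Choosing the delays.* For every real $z$ we have $\sum_{d\in\mathbb Z}2^{-|d-z|}\le3$. Hence uniform independent delays give $\mathbb E\kappa_e\le3\delta$. Lemma 1, with $f_e=\Phi_e\kappa_e$ and $w_e=\Phi_e$ on active edges, finds delays with
$$\sum_e\Phi_e\kappa_e\le4\delta\sum_e\Phi_e .$$

*Running a block.* Perform each step using Lemma 2, with $\Psi_\tau$ on active edges and $\Gamma$ on the others. A node that does not halve ignores its bit. On an inactive edge at most one endpoint halves, so the $\mathbb E_\delta$-value of the new $\Gamma$ is at most the old $\Gamma$. By Lemma 5, the block multiplies the total potential by at most
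$$e^{3000\delta}(1+2640\delta)\le e^{6000\delta}.$$

*Finishing.* After $\lfloor k/b\rfloor$ blocks, the total has grown by a factor of at most $e^{6000k/b^2}\le e^{0.001}$, and all cells have size less than $2^b$. Perform $b$ more steps, in which every cell of size at least two is halved. Use Lemma 2 with $\Gamma$ on all edges. These steps lose a factor of at most $(1+\delta)^b\le e$.

All cells now have size one, and each monochromatic edge has $\Gamma=1$. Since $e^{1.001}<3$, the bound follows. There are $O(k+b)$ applications of Lemmas 1 and 2, each taking $O(b+\log^*\zeta)$ rounds.

*Message size.* Neighbors exchange their delays and the counts $a_0,c_0$ once per block. In every step they exchange their cell endpoints, cell sizes and split points. For each of the at most four outcomes, each of $a$, $c$, $U$ and the two summands of $N$ can then be computed by one endpoint from its own list. These are polynomially bounded integers. After exchanging them, both endpoints know the edge function. ∎

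### 3.4 Proof of Theorem 1

Compute a proper coloring with $\zeta=O(\Delta^2)$ colors. Then repeat the following iteration on the subgraph of the $n'$ uncolored nodes, with degrees taken in that subgraph.

Each node $v$ has at least $\deg(v)+1$ list colors not used by colored neighbors. For this iteration it selects $s_v$ of them, where $s_v$ is the largest power of two not exceeding $\deg(v)+1$. Thus $\deg(v)<2s_v$, and
$$\sum_{uv}(s_us_v)^{-1/2}\le\sum_{uv}\frac12\Big(\frac1{s_u}+\frac1{s_v}\Big)=\sum_v\frac{\deg(v)}{2s_v}\le n'.$$
Proposition 4 gives at most $3n'$ monochromatic edges in $O(\log^{3/2}\Delta)$ rounds. By Lemma 3, at least $n'/24$ nodes can keep their colors. Hence $O(\log n)$ iterations suffice. ∎

## 4. Removing the dependence on Δ

This section works in LOCAL, separately in each connected component. The identifiers serve as the proper $\zeta$-coloring. Write $\lambda=\log n$.

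**Lemma 6.** Let $1\le k\le\lceil\lambda\rceil$ be an integer. In $O((\lambda^2/k)\log^*\zeta)$ rounds, every node can be assigned a *center* at distance $O(\lambda/k)$, such that the neighbors of any one node have at most $D=2^{6k+13}(\lambda+1)^2$ distinct centers.

*Proof.* Put $r_i=2\lfloor i/k\rfloor$ and $T_i=2^{13}\cdot64^{\,k-(i\bmod k)}$.

At time $t$, the unassigned nodes are partitioned into sets $V_{i,j}$ with $i+j=t$. Here $i$ counts a node's successes and $j$ its failures. Each pair $(i,j)$ also has a set $S_{i,j}$ of candidate centers. Initially $V_{0,0}$ and $S_{0,0}$ contain all nodes. For $v\in V_{i,j}$, let $B_v$ be the set of nodes of $S_{i,j}$ within distance $r_i+2$ of $v$. We maintain two invariants.

* **(I)** $|S_{i,j}|\le\sigma:=n2^t16^{-i}$ and $|V_{i,j}|\le\nu:=n2^t16^{-j}$.
* **(II)** Let $v\in V_{i,j}$. If $k\mid i$, then $S_{i,j}$ has a node within distance $r_i$ of $v$. Otherwise $|B_v|\ge T_i$.

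All pairs with $i+j=t$ are processed in parallel, as follows.

*Retiring.* If $|B_v|<T_i$, then $k\mid i$ by (II). Node $v$ takes as its center a node of $S_{i,j}$ within distance $r_i$, and retires.

*Sampling.* Give each $z\in S_{i,j}$ a label $x_z\in\{0,1\}$ with $\Pr[x_z=1]=1/32$. For the remaining nodes $v\in V_{i,j}$, put
$$Y_v=\frac1{|B_v|}\sum_{z\in B_v}(32x_z-1),\qquad F=\frac{16}\sigma\sum_zx_z+\frac{64}\nu\sum_vY_v^2 .$$
Since $\mathbb EY_v^2=31/|B_v|\le31/2^{13}$, we have $\mathbb EF\le3/4$.

The off-diagonal terms of $Y_v^2$ have mean zero, and their maxima sum to at most $2^{10}$. So we can apply Lemma 1, on the graph joining candidates that share a set $B_v$, with $\sum_ew_e\le2^{16}$ and $\delta=2^{-18}$. It finds labels with $F\le1$.

Let $S'_{i,j}=\{z:x_z=1\}$. Then $|S'_{i,j}|\le\sigma/16$. Say that $v$ *fails* if $|B_v\cap S'_{i,j}|<|B_v|/64$, and *succeeds* otherwise. Failure implies $Y_v^2>1/4$, so at most $\nu/16$ nodes fail.

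*Updating.* Successful nodes move to $V_{i+1,j}$, and failed nodes move to $V_{i,j+1}$. For $i+j=t+1$, set $S_{i,j}=S'_{i-1,j}\cup S_{i,j-1}$, where sets with a negative index are empty.

Each new set has two sources, each of size at most half the new bound. This proves (I). A failed node keeps (II) because its candidate set only grows. A successful node retains at least $T_i/64$ candidates within distance $r_i+2$. If $k\nmid i+1$, then $T_i/64=T_{i+1}$ and $r_{i+1}=r_i$. Otherwise $r_{i+1}=r_i+2$. So (II) holds in both cases.

*Running time.* Suppose $t>\lambda$. Since $\max(i,j)\ge t/2$, one of the bounds in (I) is at most $n2^{-t}<1$. Together with (II), this makes $V_{i,j}$ empty. So all nodes retire by time $\lambda$. Each application of Lemma 1 takes $O(\log^*\zeta)$ rounds of communication over distance $O(\lambda/k)$.

*Number of centers.* Suppose $u$ and $u'$ have a common neighbor and both retire from $V_{i,j}$. Then the center of $u'$ lies in $B_u$, and $|B_u|<2^{6k+13}$. There are at most $(\lambda+1)^2$ pairs $(i,j)$, which gives the bound $D$. ∎

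The centers can perform most of the rounding at once.

**Lemma 7.** Fix a constant $\pi>0$ and centers as in Lemma 6. Suppose each node of a subgraph $H$ has a nonempty family of at most $4n$ disjoint half-open intervals. Consider choosing one interval $I_v$ per node, uniformly and independently.

For an interval $I$ of $v$, let $\mu(v,I)$ be the expected number of $H$-neighbors $u$ of $v$ with $I_u\cap I\ne\emptyset$. For each center $z$, let $\mathcal E_z$ be an event of probability at least $\pi$ that depends only on the choices of the nodes assigned to $z$. Assume that $z$ can learn this event in $O(\lambda/k)$ rounds.

Let $\Lambda=\lceil\log(8n^2/\pi)\rceil$, and let $M$ be the least power of two that is at least $D\Lambda$. In $O(\lambda/k)$ rounds, one can choose intervals such that all events $\mathcal E_z$ hold and each $v$ has at most $2\mu(v,I_v)+M$ neighbors in $H$ whose intervals meet $I_v$.

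*Proof.* Fix $z$. For a node $v$ and an interval $I$ of $v$, let $X$ count the $H$-neighbors of $v$ that are assigned to $z$ and choose an interval meeting $I$. This is a sum of independent indicators, so $\mathbb E2^X\le e^{\mathbb EX}$. Hence $\Pr[X>2\mathbb EX+\Lambda]\le2^{-\Lambda}$.

There are at most $4n^2$ pairs $(v,I)$, so with probability at least $1-\pi/2$ all of them satisfy $X\le2\mathbb EX+\Lambda$. Some outcome therefore satisfies these bounds together with $\mathcal E_z$. The center gathers its $O(\lambda/k)$-neighborhood, finds such an outcome, and announces it.

For each $v$, summing over the at most $D$ centers of its neighbors proves the claim. ∎

Note that $\log M=O(k+\log\lambda)$.

**Proof of Theorem 2.** Compute centers once, with $k=\lceil\lambda^{2/5}\rceil$, and let $\pi=1/2$.

Consider an iteration with $n'$ uncolored nodes, and select lists of size $s_v$ as in Section 3.4. Call $v$ *big* if $s_v\ge M$, and *small* otherwise. Let $H$ be induced by the big nodes. Split the initial cell of each big node into $s_v/M$ cells of size $M$.

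Two families of $\ell$ and $\ell'$ disjoint half-open intervals have at most $\ell+\ell'$ intersecting pairs, because in each such pair one interval contains the other's left endpoint. So random cells of adjacent big nodes $u,v$ meet with probability at most $M/s_u+M/s_v$. Therefore
$$\mathbb E\sum_v\mu(v,I_v)\le2M\sum_v\frac{\deg(v)}{s_v}\le4Mn'.$$

Let $\mathcal E_z$ be the event that the sum of $\mu(v,I_v)$ over the nodes assigned to $z$ is at most twice its expectation. By Markov's inequality it has probability at least $1/2$. Apply Lemma 7, restrict each big list to its chosen cell, and delete the edges of $H$ whose cells are disjoint. Deleted edges cannot become monochromatic. At most $(16Mn'+Mn')/2\le9Mn'$ edges of $H$ remain.

These edges contribute at most $9n'$ to the sum in Proposition 4. For every other edge, the endpoint $v$ with the shorter list is small, and we charge it at most $1/s_v$. These charges total at most $2n'$.

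Proposition 4, applied to lists of size at most $M$, now gives at most $33n'$ monochromatic edges. Lemma 3 colors $\Omega(n')$ nodes, so $O(\lambda)$ iterations suffice. The total number of rounds is
$$O\Big(\frac{\lambda^2}k\log^*\zeta+\lambda\Big(\frac\lambda k+k^{3/2}+k\log^*\zeta\Big)\Big)=O(\lambda^{8/5}\log^*\zeta).\qquad∎$$

## 5. Nearly linear rounding time for a common palette

When all nodes halve the same palette, the second-order loss also disappears.

**Proposition 8.** Let $k\ge2$. Suppose each node has a function $g_v:\{\pm1\}^k\to\mathbb R$. Suppose each edge has a weight $w_e\ge0$ and a length $\ell_e\in\{0,\dots,k\}$, known to both endpoints. In $O(k\log k\,(\log k+\log^*\zeta))$ rounds, with $O(\log\zeta)$-bit messages, the nodes can choose strings $y_v\in\{\pm1\}^k$ with
$$\sum_vg_v(y_v)+\sum_{e=uv}w_e\,\mathbf 1[y_u,y_v\text{ agree on the first }\ell_e\text{ bits}]\le\sum_v\mathbb Eg_v+2\sum_ew_e2^{-\ell_e},$$
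where expectations are over uniform strings.

*Proof.* We define a procedure $\mathcal P_j$ that reads a fixed number $t_j$ of bits and outputs $2^j$ of them. Procedure $\mathcal P_0$ reads one bit and outputs it. Procedure $\mathcal P_{j+1}$ first reads a control bit.

* If the bit is $+1$, it runs $\mathcal P_j$ twice and then discards $2^j$ bits.
* If the bit is $-1$, it discards $2^j$ bits and then runs $\mathcal P_j$ twice.

Thus $t_{j+1}=2t_j+2^j+1$, which gives $t_j\le(j+1)2^j$. Uniform input gives uniform output. By induction, the $i$-th output of $\mathcal P_j$ always occurs in a fixed window of $2^j$ consecutive steps.

Let $J=\lceil\log k\rceil$ and $\delta=1/(4J)$. Each node runs $\mathcal P_J$ and takes its first $k$ outputs as $y_v$.

Define edge potentials on input histories by backward induction. The last potential is the edge's term in the statement, and each earlier one is the $\mathbb E_\delta$-value of the next. For node terms use conditional expectations. Choose the input bits by $t_J$ applications of Lemma 2. The total potential never increases, so it remains to bound the initial potential of an edge.

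That potential is the expectation of the edge's term under some random process with the following property: given the past, each of the two current bits is fair, and they agree with probability at most $(1+\delta)/2$.

*Claim.* Suppose both endpoints start $\mathcal P_j$ in the same step. Given any past, they agree on any specified $f$ outputs with probability at most $(1+\eta_j)2^{-f}$, where
$$\eta_0=\delta,\qquad\eta_{j+1}=(1+\delta)(\eta_j+\eta_j^2/2).$$

The case $j=0$ is immediate. For $\mathcal P_{j+1}$, suppose first that the control bits differ. By the window property, one node produces each output strictly after the other node has produced the corresponding one. Each output of the later node is fair given the past, so the probability is exactly $2^{-f}$.

If the control bits agree, two applications of the inductive hypothesis give the bound $(1+\eta_j)^22^{-f}$. The overall probability is thus at most
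$$2^{-f}\Big(1+\frac{1+\delta}2\big((1+\eta_j)^2-1\big)\Big)=(1+\eta_{j+1})2^{-f}.$$
This proves the claim.

Whenever $\eta_j\le2\delta$, we have $\eta_{j+1}\le(1+\delta)^2\eta_j$. By induction, $\eta_j\le\delta(1+\delta)^{2j}\le2\delta\le1$ for all $j\le J$. So the initial potential of $e$ is at most $2w_e2^{-\ell_e}$. ∎

### Proof of Theorem 3(a) and (b)

Let $Q\in[\Delta+1,2\Delta]$ be the number of colors, and let $k=\max(2,\lceil\log Q\rceil)$. First compute a proper $O(\Delta^2)$-coloring.

Let $L_v$ be the set of colors not used by colored neighbors of $v$. The *scale* of $v$ is $j_v=\max(0,\lfloor\log(|L_v|/4)\rfloor)$. The number of uncolored neighbors of $v$ is less than $|L_v|<8\cdot2^{j_v}$.

**Hash functions.** Call a map $h$ from colors to $\{\pm1\}^k$ *good* for a set $X$ at scale $j$ if the strings in $h(X)$ have at least $2^{j-1}$ distinct prefixes of length $j$. At scale $0$, every map is good for every nonempty set. If $j\ge1$ and $|X|=4\cdot2^j$, a random map is bad with probability at most $2^{2^j}2^{-|X|}=2^{-3\cdot2^j}$.

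Take $T$ independent random maps $h_1,\dots,h_T$, and put $\beta_j=2\log Q+1+T/(3\cdot2^j)$. The probability that some set of size $4\cdot2^j$ has at least $\beta_j$ bad maps is at most
$$Q^{4\cdot2^j}\,2^T\,2^{-3\cdot2^j\beta_j}\le2^{-3\cdot2^j}.$$
These probabilities sum to less than one over $j\ge1$. So some sequence of maps avoids all these events. Every node finds the lexicographically first such sequence without communication.

In iteration $i$, an uncolored node *participates* if $h_i$ is good for its list at its scale. Lists only shrink, so all lists that $v$ has at a scale $j\ge1$ contain a common set of size $4\cdot2^j$. A map that is bad for a list is also bad for this subset. Hence, if $v$ passes through at most $S$ scales, it misses at most
$$T/3+S(2\log Q+1)\tag{7}$$
iterations while uncolored.

**One iteration.** Nodes have weights $\omega_v$, initially $1$. Let $W$ be the total weight of the participants. Call a string *usable* for $v$ if its first $j_v$ bits agree with $h_i(c)$ for some $c\in L_v$. Apply Proposition 8 to the graph of participants, with
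$$g_v=-\omega_v\mathbf 1[y_v\text{ is usable}],\qquad w_{uv}=\min(\omega_u,\omega_v)/64,\qquad\ell_{uv}=\min(j_u,j_v).$$
Charging each edge to an endpoint of smaller scale gives $\sum_ew_e2^{-\ell_e}\le8W/64$. The resulting objective is therefore at most $-W/2+W/4=-W/4$.

Each node with a usable string tentatively takes a corresponding color. By the bound on the objective, these nodes have total weight $W'\ge W/4$. Equal colors imply agreement on the first $\ell_e$ bits, so the monochromatic edges satisfy $\sum\min(\omega_u,\omega_v)\le64W'$. Lemma 3 then colors nodes of total weight at least $W/2048$.

Multiply the weight of every participant that remains uncolored by $(1-1/2048)^{-1}$. Neighbors can track these weights with one bit per iteration.

**Number of iterations.** The total weight of uncolored nodes never exceeds $n$. So a node that is still uncolored has participated $O(\log n)$ times. By (7), a suitable $T=O(\log n+S\log Q)$ colors all nodes. Each iteration takes $O(\log\Delta\,(\log\log\Delta)^2)$ rounds.

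For (a), use $S=O(\log\Delta)$. For (b), all list sizes stay between $\varepsilon\Delta$ and $2\Delta$, so $S=O(1)$. ∎

### Proof of Theorem 3(c)

Let $Q=\lceil(1+\varepsilon)\Delta\rceil$ and $\eta=\varepsilon/4$. Use Lemmas 6 and 7 with $k=\lceil\sqrt\lambda\rceil$ and $\pi=\eta/2$, so that $\log M=O(\sqrt\lambda)$. If $Q\le M$, part (b) already gives the result.

Otherwise, let $Q'\le4\Delta$ be the least power of two that is at least $Q$. Split $[0,Q')$ into intervals of $M$ integers each, the same for all nodes. Call an integer in this range *free* for $v$ if it is less than $Q$ and is not the color of a neighbor. At least an $\eta$ fraction of the integers are free for each node.

Consider an iteration with $n'$ uncolored nodes, and let $H$ be the graph they induce. We have $\mu(v,I)\le\Delta M/Q'\le M$.

Let $\mathcal E_z$ be the event that the free fraction of $I_v$, averaged over the uncolored nodes assigned to $z$, is at least $\eta/2$. Centers with no such nodes are ignored. This average lies in $[0,1]$ and has mean at least $\eta$, so $\Pr[\mathcal E_z]\ge\eta/2$. Lemma 7 chooses intervals for which all these events hold and each node shares its interval with at most $3M$ neighbors.

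Keep only the edges whose endpoints share an interval. Use Proposition 8 to choose the remaining $\log M$ bits of each color, with $g_v=-\mathbf 1[\text{the color is free for }v]$, $w_e=\eta/12$ and $\ell_e=\log M$. The objective is at most
$$-\frac{\eta n'}2+2\cdot\frac\eta{12}\cdot\frac{3Mn'}2\cdot\frac1M=-\frac{\eta n'}4 .$$
So the number $W'$ of nodes with a free color is at least $\eta n'/4$, and there are at most $12W'/\eta$ monochromatic edges. Lemma 3 colors $\Omega(n')$ nodes.

Computing the centers takes $\tilde O(\lambda^{3/2})$ rounds. Each of the $O(\lambda)$ iterations takes $\tilde O(\sqrt\lambda)$ rounds. ∎
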